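\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bk}{\mathbf k}
\newcommand{\ba}{\mathbf a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\epsilon}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{R\mathcal{H}om}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\ms}{\operatorname{ss}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
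\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\title{Family Floer cohomology over the Novikov ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a closed symplectic manifold with a Lagrangian torus fibration without singular fibres. We lift the family Floer functor from the Novikov field to the Novikov ring, with values in twisted modules over the power-bounded functions on the mirror. In the sense of almost mathematics, the lift is fully faithful, and its image generates all complete modules. The mirror therefore computes the torsion in Floer cohomology, and a Lagrangian is determined as a submanifold by its sheaf. The Lagrangians are assumed to bound no holomorphic discs. They need not have vanishing Maslov class, and there is no hypothesis on the base.
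\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $\pi\colon X\to Q$ be a Lagrangian torus fibration, without singular fibres, of a closed connected symplectic manifold of dimension $2n$. Its mirror is a rigid analytic space $Y$ over the Novikov field $\Lambda$, equipped with a gerbe $\alpha_X$. A point of $Y$ is a pair $(q,b)$, where $b$ is a unitary local system of rank one on the fibre $F_q$.

Building on ideas of Fukaya \cite{F} and Kontsevich--Soibelman \cite{KoS}, Abouzaid \cite{A1} assembled the groups $HF^*((F_q,b),L;\Lambda)$ into a twisted coherent sheaf on $Y$. He assumed that $\pi_2(Q)=0$, and that $L$ is $\bZ$-graded and bounds no holomorphic disc. Under the same hypotheses he later proved that this construction gives a fully faithful functor \cite{A2,A3}. Tu \cite{Tu} and Yuan \cite{Yu} constructed corrected mirror spaces for fibres which bound discs.

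These results are over the field $\Lambda$. Floer cohomology, however, is defined over the valuation ring $\Lambda_0$, and its torsion carries quantitative information such as bounds on displacement energy \cite{FOOO}. As observed in \cite[\S3.5]{A1}, the gluing maps used there are not defined over $\Lambda_0$. We give a different construction, and prove homological mirror symmetry over $\Lambda_0$.

\subsection{An example with torsion}
Let $X=(\bR/\bZ)^2$ with $\pi(q,p)=q$. The sections $p=f'(q)$ are all mirror to $\cO_Y$. Over $\Lambda_0$ they are distinguished by a metric on this line bundle: the unit ball consists of the functions $\xi$ with $\val\xi+f\geq0$.

Caustics produce something which is not a metric. The curve $L=\{q=r\cos2\pi p\}$, with $0<r<1/2$, is Hamiltonian isotopic to $F_0$, so its mirror is a skyscraper sheaf. For $0<|q|<r$ the curves $F_q$ and $L$ bound two bigons of different areas. If $a(q)$ is the smaller area, their Floer cohomology is $\Lambda_0/T^{a(q)}$. The mirror of $L$ over $\Lambda_0$ must thus contain torsion spread over the whole interval $(-r,r)$.

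\subsection{Statement of the results}
Fix a ground field $\bk$ and an integer $h\geq0$. All complexes are $\bZ/h$-graded. A \emph{brane} is a closed embedded Lagrangian $L$ with a $\bZ/h$-grading and a tame almost complex structure $J_L$, such that all $J_L$-holomorphic discs with boundary on $L$, and all $J_L$-holomorphic spheres meeting $L$, are constant. Unless $\bk$ has characteristic $2$, we take $h$ even and equip $L$ with a relative Pin structure as in \cite[\S3.1]{A1}. The setting of \cite{A1} is $h=0$ and $\pi_2(Q)=0$. For $h=1$ in characteristic $2$ there is no topological condition on $L$.

Let $\cO$ be the direct image of $\cO_Y$ on $Q$, and let $\cO^+\subset\cO$ consist of the functions whose values lie in $\Lambda_0$. Our results are stated for \emph{almost} modules: we neglect modules annihilated by the maximal ideal $\fm\subset\Lambda_0$. This loses neither the rank nor the torsion exponents of a finitely presented module. Write $\widehat D(\cO^+,\alpha_X)$ for the derived category of $T$-adically complete $\alpha_X$-twisted almost $\cO^+$-modules, defined in Section \ref{sec:background}.

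\begin{thm}\label{thm:sheaf}
Every brane $L$ determines an object $\cL^+$ of $\widehat D(\cO^+,\alpha_X)$, up to isomorphism, with the following properties.
\begin{enumerate}
\item For every $\eps>0$ there is, locally on $Q$, a map to $\cL^+$ from a finite free complex of $\cO^+$-modules whose cone has cohomology annihilated by $T^\eps$. In particular $\cL=\cL^+\otimes\Lambda$ is a twisted perfect complex on $Y$.
\item If $F_q$ is transverse to $L$, the derived fibre of $\cL^+/T^N$ at $(q,b)$ computes $HF^*((F_q,b),L;\Lambda_0/T^N)$ for every $N$. If $\pi_2(Q)=0$, the same holds over $\Lambda_0$, and the derived fibre of $\cL$ computes $HF^*((F_q,b),L;\Lambda)$ at every point of $Y$.
\end{enumerate}
\end{thm}

Inverting $T$ recovers the main theorem of \cite{A1} in its derived form. Branes are \emph{in general position} if they are pairwise transverse and have no triple points. An ordered collection of such branes spans a directed Fukaya $A_\infty$ category over $\Lambda_0$.

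\begin{thm}\label{thm:ff}
For branes $L_1,\dots,L_r$ in general position, the assignment $L_i\mapsto\cL_i^+$ extends to a $\Lambda_0$-linear $A_\infty$ functor $\Phi$. For $i<j$ the map
\[
\Phi^1\colon CF^*(L_i,L_j;\Lambda_0)\to\RHom_{\cO^+}(\cL_i^+,\cL_j^+)
\]
is an almost quasi-isomorphism.
\end{thm}

Thus the dg category $\cF$ spanned by the sheaves $\cL^+$ is a model for the Fukaya category over $\Lambda_0$, regarded as in \cite{KoS} as a structure defined on transverse sequences.

\begin{thm}\label{thm:gen}
Suppose that $X$ contains a non-empty brane, as is the case if $\pi_2(Q)=0$. Then the Yoneda functor is an equivalence from $\widehat D(\cO^+,\alpha_X)$ to the derived category of complete almost $\cF$-modules. The same holds if $\cF$ is replaced by the subcategory spanned by the Hamiltonian images of any one non-empty brane.
\end{thm}

No section or polarisation is required. The last assertion is special to the Novikov ring: over $\Lambda$, the Hamiltonian images of a fibre are all mirror to the same point.

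\begin{cor}\label{cor:main}
Let $L$ and $L'$ be branes.
\begin{enumerate}
\item If they are transverse, then $\RHom(\cL^+,\cL'^+)$ determines the torsion exponents of $HF^*(L,L';\Lambda_0)$ and the number of points of $L\cap L'$.
\item If $\cL^+\cong\cL'^+$, then $L=L'$ as submanifolds of $X$.
\item $HF^*(L,L';\Lambda)\cong\operatorname{Ext}^*_Y(\cL,\cL')$.
\end{enumerate}
\end{cor}

Part (3) is the full faithfulness statement of \cite{A2,A3}, without the hypotheses on $\pi_2(Q)$ and on the Maslov class. Their removal was anticipated in the introduction to \cite{A3}.

\subsection{Methods and earlier work}
The proof has three main ingredients. First, we count curves only up to a finite energy, and only near a given fibre. These counts are patched by a homotopy colimit, and convergence is recovered afterwards by Newton's method. Second, by completeness it suffices to prove Theorem \ref{thm:ff} modulo a small power of $T$, where holomorphic curves are local. Third, a removable singularity lemma for microsupports shows that the caustics contribute nothing.

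Several tools are borrowed. Limits over negative Hamiltonians are the basis of the Fukaya category over $\Lambda_0$ of Abouzaid--Groman--Varolgunes \cite{AGV}. The indexing by large posets is modelled on \cite{GPS}, the parameter spaces of strips on \cite{A1,A2}, and the rescaled complex structures on \cite{KoS}. Viterbo \cite{V} used filtered Floer theory to attach sheaves to exact Lagrangians in cotangent bundles, and computed their morphisms. Our microsupport is Tamarkin's \cite{Ta}. Its translation to almost $\Lambda_0$-modules is due to Kuwagaki \cite{Ku}; see also \cite{IK,Sch}.

Mirror symmetry over the Novikov ring has been studied with sheaves in place of Floer theory. Kuwagaki--Zhang \cite{KZ} treat toric varieties, and Haiden--Katzarkov--Kontsevich--Pandit \cite{HKKP} propose a sheaf-theoretic construction for split torus fibrations. Theorem \ref{thm:gen} is related to the approximate generation results of \cite{ABC,GVZ}.

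We use the standard transversality, compactness, gluing and orientation theory of holomorphic polygons \cite{Se}. Spheres are treated as in \cite{HS}, which applies since $2c_1(X)=0$. We do not use the main theorems of \cite{A1,A2,A3}.

\subsection{What remains open}
We do not treat singular fibres, or Lagrangians which need bounding cochains. We also do not compare our chain-level models with those of \cite{A2} and \cite{AGV}.

\section{Background}\label{sec:background}

\subsection{Almost modules on the base}
The category of almost modules is equivalent to that of the $\Lambda_0$-modules $M$ with $\fm\otimes M=M$ \cite{GR}. From now on, all modules, sheaves and values of functors are tacitly tensored with $\fm$. We write $M/T^N$ for the cone of $T^N$ on $M$. A complex is \emph{complete} if $M\simeq R\varprojlim M/T^N$, and \emph{torsion} if $M\otimes\Lambda\simeq0$. The functor $M\mapsto M\otimes^L\Lambda/\Lambda_0$ is an equivalence from complete to torsion complexes \cite{DG}. If it takes $M$ to $\cT$, then $M/T^N$ is the homotopy fibre of $T^N$ on $\cT$.

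For a continuous function $f$, let $e(f)$ be the subsheaf of the constant sheaf $\Lambda$ with stalks
\[
e(f)_q=\{c\in\Lambda\mid\val c+f(q)>0\}.
\]
It is flat, $e(f)\otimes e(g)=e(f+g)$, and $e(f)\subset e(g)$ if $f\leq g$. In integral affine coordinates the monomial $z^\gamma$, for $\gamma\in\bZ^n$, has valuation $\gamma(q)=\langle\gamma,q\rangle$. A convergent series has finitely many terms modulo $T^N$, so
\begin{equation}\label{eq:sum}
\cO^+/T^N=\bigoplus_{\gamma\in\bZ^n}e(\gamma)/T^N.
\end{equation}

\begin{lem}\label{lem:convex}
Let $K$ be compact and convex, and let $g\colon K\to\bR$ be continuous with convex sublevel sets. Then $R\Gamma(K,e(g))$ maps isomorphically to the stalk at any minimum of $g$.
\end{lem}
\begin{proof}
As a sheaf of $\bk$-vector spaces, $\Lambda/e(g)=\bigoplus_{\lambda\in\bR}\bk_{\{g\leq-\lambda\}}$. The assertion holds for each summand and for the constant sheaf $\Lambda$. Cohomology on $K$ commutes with sums.
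\end{proof}

Let $P$ be an integral affine polytope, and let $\cO^+_P$ be the ring of functions with values in $\Lambda_0$ on the affinoid over $P$. By the lemma and \eqref{eq:sum}, $R\Gamma(P,\cO^+/T^N)=\cO^+_P/T^N$. Taking the limit over $N$, and then the colimit over polytopal neighbourhoods of a point, shows that $\cO^+$ is complete.

Call a complex \emph{$\eps$-small} if $T^\eps$ annihilates its cohomology sheaves, and call a map an \emph{$\eps$-isomorphism} if its cone is $\eps$-small. A complex which is $\eps$-small for all $\eps>0$ vanishes. The letter $C$ denotes constants depending only on $n$.

\begin{lem}\label{lem:small}
Let $M$ be a complex of sheaves of $\Lambda_0$-modules on an open subset of $Q$, or of $\cO^+$-modules on a chart.
\begin{enumerate}
\item If $M$ is $\eps$-small, then $T^{C\eps}\operatorname{id}_M=0$ in the derived category. Hence $\sHom$, $\otimes^L$ and $R\Gamma$ take $\eps$-isomorphisms to $C\eps$-isomorphisms.
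\item If $M$ is complete and $M/T^\delta$ is $\eps$-small, with $C\eps<\delta$, then $M$ is $C\eps$-small.
\end{enumerate}
\end{lem}
\begin{proof}
Ideals of $\Lambda_0$ are countable increasing unions of principal ideals, so $\Lambda_0$ has global dimension at most $2$. Sheaves of modules over such a ring on an $n$-manifold have injective dimension bounded in terms of $n$ \cite[Exercise III.2]{KaS}. Embed $H^*M$ in a graded injective sheaf $I$. Maps to $I$ in the derived category are the same as maps of cohomology sheaves to $I$, so we get a map $M\to I$. Pass to its cone and repeat. This exhibits $M$ as an extension of at most $C$ such objects $I$. Since $T^\eps$ annihilates the maps from $M$ to each of them, (1) follows over $\Lambda_0$.

A torsion complex $M$ of $\cO^+$-modules is resolved by the Koszul complex of the operators $z_i\otimes1-1\otimes z_i$. Its terms are $\cO^+\otimes_{\Lambda_0}e(\gamma)\otimes_{\Lambda_0}M$ for $\gamma\in\{0,1\}^n$. Indeed, by \eqref{eq:sum} the stalks of these terms are quasi-isomorphic to $M_q[z_1^{\pm1},\dots,z_n^{\pm1}]$. The first case applies to each term.

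For (2), let $H=H^*(V,M)$ with $V$ open. By (1), $T^{C\eps}H\subset T^\delta H$, so $T^{C\eps}H$ is divisible. Completeness gives $\operatorname{Hom}(\Lambda,H)=0$, so $T^{C\eps}H=0$.
\end{proof}

\subsection{Twisted sheaves}
The bundle $T^*Q$ acts on $X$ by fibrewise translations. Two local Lagrangian sections differ by some $df$, where $f$ is unique up to the sheaf $\Aff$ of integral affine functions. For $f\in\Aff$, let $\exp(f)=T^{f(0)}z^{df}$ be the monomial with valuation $f$. Multiplication by it is an isomorphism $\cO^+\otimes e(f)\to\cO^+$.

\begin{defin}
An \emph{$\alpha_X$-twisted $\cO^+$-module} assigns an $\cO^+$-module $M_\sigma$ to each local Lagrangian section $\sigma$, and an isomorphism $\iota_f\colon M_\sigma\otimes e(f)\to M_{\sigma-df}$ to each smooth function $f$. These data commute with restriction, and satisfy $\iota_{f+g}=\iota_f\iota_g$, and $\iota_f=\exp(f)$ for $f\in\Aff$.
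\end{defin}

These modules form a Grothendieck abelian category, and $\widehat D(\cO^+,\alpha_X)$ consists of the complete objects of its derived category. Inverting $T$ turns $e(f)$ into $\Lambda$. A choice of sections on a cover then gives the twisted sheaves of \cite[\S2.4]{A1}.

A Lagrangian section $\tau$ defines a twisted module $\ell_\tau$ by $(\ell_\tau)_\sigma=\cO^+\otimes e(g)$, where $\tau=\sigma+dg$. Different choices of $g$ are identified using $\exp$. If $\tau'=\tau+dE$ for a function $E\geq0$, the inclusion $e(g)\subset e(g+E)$ defines a morphism
\begin{equation}\label{eq:TE}
T^E\colon\ell_\tau\to\ell_{\tau'}.
\end{equation}
We have $T^ET^{E'}=T^{E+E'}$, and $T^E$ vanishes modulo $T^N$ where $E\geq N$.

\subsection{Microsupport}
We need the following properties of the microsupport $\MS$ of a complex of sheaves of $\bk$-vector spaces \cite[\S\S5.1--5.4, Exercise V.7]{KaS}. For unbounded complexes, which include the periodic ones, see \cite{RS}.
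\begin{itemize}
\item[(a)] $\MS$ is local and decreases on passing to summands. For a cone or a direct sum, it lies in the closure of the union of the microsupports of the terms.
\item[(b)] $\MS(M\boxtimes M')\subset\MS(M)\times\MS(M')$. If $\MS(M)\cap-\MS(M')$ lies in the zero section, then $\MS(M\otimes M')\subset\MS(M)+\MS(M')$.
\item[(c)] For a closed domain $B$ with smooth boundary, $\MS(\bk_B)$ consists of the zero section over $B$ and the inward conormals.
\item[(d)] If $f$ is proper on the support of $M$, every element of $\MS(Rf_*M)$ pulls back, at some point of the fibre, to an element of $\MS(M)$.
\item[(e)] If $M$ lives on $\bR$ and $\MS(M)$ contains no negative covector, then $R\Gamma([a,b],M)\to M_b$ is an isomorphism.
\end{itemize}
For a complex $M$ of sheaves of $\Lambda_0$-modules on an open set $V\subset Q$, let $\widetilde M=M\boxtimes_{\Lambda_0}e(t)$ on $V\times\bR_t$. Up to isomorphism it is invariant under translation in $t$. Put
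\[
\ms(M)=\{(q,p)\in T^*V\mid(q,0;-p,-1)\in\MS(\widetilde M)\}.
\]
This set inherits property (a). The substitution $t\mapsto t+g(q)$ shows that $\ms(M\otimes e(g))=\ms(M)+dg$. In particular $\ms(e(g)/T^\delta)$ lies in the graph of $dg$.

\begin{lem}\label{lem:vanish}
If $M$ is a torsion complex on $Q$ and $\ms(M)$ misses the zero section, then $R\Gamma(Q,M)=0$.
\end{lem}
\begin{proof}
By (d), property (e) applies to the direct image $R\Gamma(Q,M)\otimes e(t)$ of $\widetilde M$. By Lemma \ref{lem:convex}, the map in (e) is multiplication by $T^{b-a}$ on $R\Gamma(Q,M)$. A torsion complex on which $T$ is invertible vanishes.
\end{proof}

Call $M$ \emph{continuous} if, for every $\eps>0$, each point has a neighbourhood in which $R\Gamma(K,M)\to R\Gamma(K',M)$ is an $\eps$-isomorphism for all non-empty compact convex sets $K'\subset K$. This holds if, for every $\eps$, the complex $M$ is locally joined to a constant complex by a zigzag of two $\eps$-isomorphisms. Continuity is preserved by tensoring with $e(g)$, since $e(g(q)-\eps)\subset e(g)$ is a $2\eps$-isomorphism near $q$. Call a closed subset of $Q$ \emph{thin} if it lies in the image of a smooth map from a compact $(n-1)$-manifold.

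\begin{lem}[Removal of singularities]\label{lem:remove}
Let $M$ be a continuous complex on a convex chart $V$. Let $\Sigma$ be thin, and let $D$ be a compact convex set of covectors. Suppose that, locally on $V\setminus\Sigma$, the complex $M$ is a finite iterated extension of shifts of sheaves $e(g)/T^\eta$ with $dg\in D$. Then $\ms(M)\subset V\times D$.
\end{lem}
\begin{proof}
It suffices to prove, for each vector $v\neq0$, that $\langle p,v\rangle\geq\min_D\langle\cdot,v\rangle$ on $\ms(M)$. Tensoring with $e(g)$ for a linear function $g$, we may assume that this minimum is $0$. Choose linear coordinates $(w,y)$ with $v=\partial_y$. We claim that
\[
I(w)=R\Gamma_c(\{w\}\times(a,b],M)
\]
vanishes whenever the closed segment lies in $V$. This complex is the fibre of the restriction from the closed segment to its initial point. A subdivision of the segment exhibits it as an extension of the corresponding complexes for the pieces.

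If the segment misses $\Sigma$, the claim follows from Lemma \ref{lem:convex}, since each $g$ is non-decreasing in $y$. If it meets $\Sigma$ in finitely many points, only arbitrarily short pieces around these points contribute, and continuity gives the claim. By Sard's theorem this settles a dense set of $w$.

Now fix $w_0$ and $\eps$. Choose $a=y_0<\dots<y_r=b$ and a compact convex neighbourhood $W$ of $w_0$, so that each $W\times[y_{i-1},y_i]$ lies in a neighbourhood given by continuity. The complex $R\Gamma_c(W\times(a,b],M)$ is the fibre of
\[
\bigoplus_{1\leq i\leq r}R\Gamma(W\times[y_{i-1},y_i],M)\to\bigoplus_{0\leq i<r}R\Gamma(W\times\{y_i\},M),
\]
and likewise for $I(w)$. Restriction to $I(w)$ is therefore a $2\eps$-isomorphism for every $w\in W$, however large $r$ is. Taking $w$ in the dense set shows that $I(w_0)$ is $4\eps$-small. This proves the claim.

Work now in a small box, and add a second copy $y'$ of the coordinate $y$. Let $\rho$ forget $y'$ and let $\rho'$ forget $y$. By the claim and proper base change, restriction to $y'=y$ gives an isomorphism
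\[
R\rho_*\bigl(\rho'^{-1}(\widetilde M_{\{y'\leq b\}})\otimes\bk_{\{y\leq y'\}}\bigr)\simeq\widetilde M\quad\text{on }\{y<b\}.
\]
By (b), (c) and (d), the $dy$ component of every element of $\MS(\widetilde M)$ is non-positive. Hence $\langle p,v\rangle\geq0$ on $\ms(M)$.
\end{proof}

\section{Local constructions}

\subsection{Discs on the fibres}
Let $\theta$ consist of a metric $g$ on $Q$ and a Lagrangian complement to $\ker d\pi$. Such pairs form a convex set. Let $J_\theta$ be the compatible almost complex structure which exchanges the two distributions and makes $\pi$ a Riemannian submersion. Write $\lambda\theta$ for the result of multiplying $g$ by $\lambda$.

\begin{lem}\label{lem:adiabatic}
Given $N$ and a compact set of $\theta$, the following holds for all large $\lambda$: every $J_{\lambda\theta}$-holomorphic sphere, or disc with boundary on a fibre, of area at most $N$ is constant.
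\end{lem}
\begin{proof}
Lift such a curve $u$ to the pullback $\widetilde X$ of $X$ to the universal cover $\widetilde Q$. Let $q$ be the image of its boundary, or of any point if $u$ is a sphere. We may assume that $q$ lies in a fixed compact set.

Use action-angle coordinates with the actions multiplied by $\lambda$. On balls of a fixed radius, the form $\lambda\omega$ is then standard, and the metric $\lambda\omega(\cdot,J_{\lambda\theta}\cdot)$ is uniformly comparable to the Euclidean one. By the monotonicity lemma \cite{Si}, each such ball centred on $u$ and missing its boundary contains $\omega$-area at least $c/\lambda$, with $c$ independent of $\lambda$. These balls project to sets of $g$-diameter $O(1/\lambda)$. If $\pi u$ reaches distance $R\geq1$ from $q$, the number of disjoint balls is at least a constant times $R\lambda$. So $\pi u$ stays in a compact subset of $\widetilde Q$ which is independent of $\lambda$.

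On $\widetilde X$ there are global action coordinates $I_j$ vanishing on $F_q$. They generate a free torus action. For a fixed connection form $(\vartheta_j)$, suitably normalised, $\omega-d\sum I_j\vartheta_j$ is the pullback of a form on $\widetilde Q$. It is bounded on our compact set by a constant $c'$, uniformly in $q$. Stokes's theorem gives
\[
\int u^*\omega\leq c'\operatorname{area}_g(\pi u)\leq c'\lambda^{-1}\int u^*\omega.
\]
Hence $u$ is constant if $\lambda>c'$.
\end{proof}

Let $\Theta_N$ be the set of $\theta$ for which the conclusion holds for all $\lambda\geq1$. These sets decrease with $N$. A family in $\Theta_N$ given near the boundary of a compact parameter space extends to the interior: extend it arbitrarily, and then rescale. If $\pi_2(Q)=0$, every $\theta$ lies in every $\Theta_N$.

\subsection{Systems of Floer data}
Fix branes $L_1,\dots,L_r$ in general position. Define their directed Fukaya category, with operations $\mu$, using regular domain-dependent almost complex structures which equal $J_{L_i}$ along the boundary labelled by $L_i$. For $H\colon X\to\bR$, let $\phi_H$ be the time-one map of its flow, and let $\|H\|=\max|H|$.

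Let $A$ be a poset in which every element has finitely many predecessors. Suppose that each $a\in A$ carries an open set $U_a\subset Q$, a number $N_a\geq1$, and a function $H_a<0$ such that $\phi_{H_a}(F_q)$ is transverse to every $L_i$ for $q\in U_a$. We require
\[
U_a\supset U_b,\qquad N_a\leq N_b,\qquad H_a<H_b\qquad\text{whenever }a<b.
\]

Consider a chain $\ba=(a_0<\dots<a_k)$ and indices $i_0<\dots<i_l$. As parameters take real numbers $s_1\geq\dots\geq s_k$ and $r_1>\dots>r_l$, up to simultaneous translation. Remove the points $(r_j,1)$ from $\bR\times[0,1]$. With $\chi$ a fixed non-decreasing cutoff function from $0$ to $1$, put
\[
H_s=H_{a_0}+\sum_{j=1}^k\chi(s_j-s)(H_{a_j}-H_{a_{j-1}}).
\]
A \emph{solution at $q$} is a choice of parameters and a $J$-holomorphic map $u$ of finite area from the punctured strip to $X$, with $u(s,0)\in\phi_{H_s}(F_q)$, which sends the upper arcs to $L_{i_0},\dots,L_{i_l}$ from right to left. The output is at $s=-\infty$. When $k=l=0$ we divide by translation and discard constant maps.

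The tame structure $J$ depends on the parameters and on the point of the strip, but not on $q$. It equals $J_{L_i}$ along the arc labelled by $L_i$. At $(s,0)$ it is $(\phi_{H_s})_*J_\theta$, for a varying $\theta\in\Theta_{N_{a_0}}$. The choices must be consistent in the usual sense. On each end, $J$ is the structure chosen for the corresponding Floer strips. Where $s_j=s_{j+1}$, it is the one chosen for the chain with $a_j$ deleted. Where the strip breaks or punctures collide, it is obtained by gluing.

We fix the sign of Hamiltonian flows so that the homotopy invariant energy is
\[
E(u)=\int u^*\omega+\int_\bR G_s(u(s,0))\,ds,\qquad G_s=-\int_0^1(\partial_sH_s)\circ\phi_{\varrho H_s}^{-1}\,d\varrho.
\]
Since $G_s\geq0$, the energy is non-negative and bounds the area. Up to energy $N_{a_0}$, our conditions on $J$ exclude all bubbling at the boundary.

\begin{defin}
These data form a \emph{partial system} if they are regular in the following sense. For every chain and every $q\in U_{a_k}$, all solutions of expected dimension at most $1$ and energy at most $N_{a_0}$ are cut out transversely, and there are no solutions with sphere bubbles within the same bounds.

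A partial system is a \emph{system} if each $A_q=\{a\mid q\in U_a\}$ is directed and $\inf_{A_q}\|H_a\|=0$. It is \emph{unbounded} if also $\sup_{A_q}N_a=\infty$ for each $q$.
\end{defin}

\begin{lem}\label{lem:open}
If a chain and its subchains are regular at $q$, they are regular near $q$. Near $q$, every rigid solution of energy at most $N_{a_0}$ is the deformation of one of the finitely many such solutions at $q$.
\end{lem}
\begin{proof}
Take solutions, possibly with spheres, at points tending to $q$, within the given bounds. A subsequence has a Gromov limit at $q$, whose components have energy at most $N_{a_0}$. Spheres do not change the index. By regularity no other component has negative expected dimension. So each has expected dimension at most $1$, is regular, and carries no sphere. By linear gluing, the terms of the subsequence are eventually regular. In expected dimension $0$ the limit can neither break nor lie on a face, and the implicit function theorem applies.
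\end{proof}

\begin{lem}\label{lem:extend}
Every partial system is contained in an unbounded system. In particular, any two systems are contained in a third.
\end{lem}
\begin{proof}
Let $q\in Q$, let $S\subset A_q$ be finite and downward closed, and let $N\geq1$ and $\eps>0$. Adjoin an element $c$ whose predecessors are the elements of $S$. Choose $N_c\geq N$ with $N_c\geq N_a$ for $a\in S$. Choose a generic $H_c<0$ with $\|H_c\|<\eps$ and $H_c>H_a$ for $a\in S$. Then $\phi_{H_c}(F_q)$ is transverse to the $L_i$, and misses the finite sets $L_i\cap L_j$ and $\phi_{H_a}(F_q)\cap L_i$ for $a\in S$. So no solution at $q$ for a chain ending in $c$ is constant.

There are finitely many new chains. Choose $J$ for them by induction on $k+l$. On the boundary of each parameter space, $J$ is prescribed by earlier choices. These are regular at $q$ up to the required energy, because $N_a$ increases along chains. A generic extension is therefore regular at $q$. Lemma \ref{lem:open} provides a neighbourhood $U_c\subset\bigcap_SU_a$ of $q$.

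Do this simultaneously for all $(q,S,N,\eps)$, with the new elements mutually incomparable. Repeat countably many times and take the union. For the last assertion, start from a disjoint union.
\end{proof}

\subsection{Energy as a function on the base}
Over $U_a$, the Lagrangian $\phi_{H_a}^{-1}L_i$ is locally a union of sections $\tau$, which we call its \emph{sheets}. Put
\[
\cC_a(L_i)=\bigoplus_\tau\ell_\tau\otimes o_\tau,
\]
where $o_\tau$ is the graded orientation line. A rigid solution $u$ at $q$ persists at nearby points, so its energy is the germ of a function $E_u\geq0$. By Stokes's theorem, $dE_u(q)$ is, up to a universal sign, the displacement of the path $\phi_{H_s}^{-1}u(s,0)$ in the flat torus $F_q$; compare \cite[Lemma 3.2]{A1}. We normalise the sign of the action of $T^*Q$ so that the input and output sheets satisfy
\begin{equation}\label{eq:flux}
\tau_{\rm out}=\tau_{\rm in}+dE_u.
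\end{equation}
Thus \eqref{eq:TE} defines a morphism $T^{E_u}$. On the stalk at $q$ it is the usual weight $T^{E(u)}z^{[\partial u]}$.

Sum $\pm T^{E_u}$ over the rigid solutions of energy at most $N_{a_0}$ which converge to $x_1,\dots,x_l$ at the punctures. By Lemma \ref{lem:open} these germs glue to maps
\[
m_\ba(x_l,\dots,x_1)\colon\cC_{a_0}(L_{i_0})/T^{N_{a_0}}\to\cC_{a_k}(L_{i_l})/T^{N_{a_0}}
\]
over $U_{a_k}$. The boundaries of the one-dimensional moduli spaces give, on each stalk and modulo $T^{N_{a_0}}$,
\begin{multline}\label{eq:rel}
\sum_{i,j}\pm m_{a_j\dots a_k}(x_l,\dots,x_{i+1})\,m_{a_0\dots a_j}(x_i,\dots,x_1)
+\sum_{0<j<k}\pm m_{a_0\dots\hat a_j\dots a_k}(x_l,\dots,x_1)\\
+\sum\pm m_\ba(x_l,\dots,\mu(\dots),\dots,x_1)=0.
\end{multline}
The signs are the usual ones for a homotopy coherent diagram of $A_\infty$ modules.

\section{From Lagrangians to sheaves over the Novikov ring}

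\subsection{Patching}
Fix a system, and let $L$ be one of the branes. The module $T^{-N_a}\cC_a/\cC_a$ only involves counts up to energy $N_a$. With $j_a$ the inclusion of $U_a$, form the bar complex
\[
\cT(L)=\bigoplus_{a_0<\dots<a_k}j_{a_k!}\,j_{a_k}^{-1}\bigl(T^{-N_{a_0}}\cC_{a_0}(L)/\cC_{a_0}(L)\bigr)[k].
\]
Its differential takes $(y;a_0\dots a_k)$ to
\[
\sum_{j=0}^k\pm(m_{a_0\dots a_j}y;a_j\dots a_k)+\sum_{j=1}^k\pm(y;a_0\dots\hat a_j\dots a_k).
\]
Here we use the inclusions $T^{-N_{a_0}}\cC_{a_j}\subset T^{-N_{a_j}}\cC_{a_j}$ and $U_{a_k}\subset U_{a_{k-1}}$. Inserting $x_l,\dots,x_1$ in the first sum defines $\Phi^l(x_l,\dots,x_1)$. By \eqref{eq:rel}, $\cT(L)$ is a torsion complex of twisted modules, and $\Phi$ is an $A_\infty$ functor.

For $0<N\leq\inf N_a$, let $\cB_N(L)$ be the kernel of $T^N$ on $\cT(L)$. It is the bar complex of the modules $\cC_a/T^N$. The stalk of either complex at $q$ involves only the chains in $A_q$. This poset is a filtered union of finite posets with a greatest element, and the bar complex of such a poset retracts to the term of that element. The cohomology of the stalk is therefore the direct limit over $A_q$ of the cohomology of the terms.

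\begin{lem}\label{lem:approx}
The inclusion $\cC_a(L)/T^N\to\cB_N(L)$ is a $2\|H_a\|$-isomorphism over $U_a$. It remains one after taking the termwise tensor product with a finite free complex of $\cO^+/T^N$-modules.
\end{lem}
\begin{proof}
Let $c=\|H_a\|$ and let $b>a$ lie in $A_q$. The stalk of $m_{ab}$ is the continuation map of a monotone path from $H_a$ to $H_b$. Since $H_b<H_a+c$, there is also a monotone continuation map from $H_b$ to $H_a+c$, and the Floer complex of $H_a+c$ is that of $H_a$. Each composite is homotopic, through monotone paths, to the continuation map for adding the constant $c$, which is $T^c$. All energies are non-negative, and we can keep $\theta\in\Theta_N$, so these homotopies exist modulo $T^N$. They survive the tensor product. Thus $T^c$ annihilates the kernel and cokernel of $m_{ab}$ on cohomology. Now pass to the limit over $b$.
\end{proof}

\begin{lem}\label{lem:indep}
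An inclusion of systems induces a quasi-isomorphism of the complexes $\cB_N(L)$, commuting with $\Phi$. For an unbounded system, $\cB_N(L)$ is the homotopy fibre of $T^N$ on $\cT(L)$.
\end{lem}
\begin{proof}
For the first assertion, apply Lemma \ref{lem:approx} in both systems and let $\|H_a\|\to0$. The cokernel of $T^N$ on $\cT(L)$ is the bar complex of the modules $T^{-N_a}\cC_a/T^{N-N_a}\cC_a$. Its transition maps vanish when $N_b\geq N_a+N$, so it is acyclic.
\end{proof}

\begin{defin}
Choose an unbounded system. Let $\cL^+$ be the complete complex corresponding to the torsion complex $\cT(L)$.
\end{defin}

The functor $\Phi$ passes to the objects $\cL^+$. By Lemmas \ref{lem:extend} and \ref{lem:indep}, neither depends on the system, up to isomorphism. Moreover
\begin{equation}\label{eq:red}
\cL^+/T^N\simeq\cB_N(L)
\end{equation}
as complexes of $\cO^+/T^N$-modules, compatibly with $\Phi$, for \emph{any} system with $N\leq\inf N_a$. A system restricts to one for any subcollection of the branes. So $\cL^+$ depends only on $L$, and $\Phi^1$ depends only on the pair and the data defining its Floer complex.

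The following partial systems are useful in computations. Let $H\leq0$ be such that $\phi_H(F_q)$ is transverse to the branes, and choose data for $k=0$ which are regular up to energy $N$ near $q$. The associated \emph{constant chain} $a_1<a_2<\cdots$ has $H_{a_j}=H-1/j$, constant $U_{a_j}$ and $N_{a_j}$, and $J$ independent of the parameters $s_j$. The only rigid solutions with $k>0$ are the constant strips, which give $m_{a_ia_j}=T^{1/i-1/j}$. The bar complex of the chain is thus quasi-isomorphic to the Floer complex $\cC_H/T^N$ of $H$, compatibly with $\Phi$. By Lemma \ref{lem:approx} we obtain a $C\|H\|$-isomorphism
\begin{equation}\label{eq:chain}
\cC_H(L)/T^N\to\cL^+/T^N
\end{equation}
near $q$. For $H=0$ it is a quasi-isomorphism.

\subsection{Convergence}\label{sec:conv}
We prove Theorem \ref{thm:sheaf}(1). The argument uses ordinary modules; the discrepancy with almost modules is absorbed in the constant $C$. Fix $q$, a small $\eps$, and $a\in A_q$ with $\|H_a\|<\eps$. In a chart around $q$ write $\cC_a=\bigoplus_j\cO^+\otimes e(g_j)$. The sections $T^{\eps-g_j(q)}$ span a finite free submodule $\cP$, with $2\eps$-small quotient near $q$.

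In this basis, the strips of energy at most $1$ at $q$ define a matrix $\mathsf d_0$ of Laurent polynomials. At $q$, it has positive valuation and $\mathsf d_0^2$ has valuation greater than $1$. On a small polytopal neighbourhood $P$ of $q$, therefore, $\mathsf d_0$ is divisible by some $T^\eta$, and $(\cP/T,\mathsf d_0)$ is a complex mapping to $\cC_a/T$.

Let $I$ be a K-injective resolution of $\cT(L)$ with injective terms, and let $I_N$ be the kernel of $T^N$ on $I$. The terms of $I_N$ are flabby, and $T\colon I_{N+1}\to I_N$ is surjective on sections. Hence $\cL^+\simeq\varprojlim I_N$. The complex $Z=\varprojlim\Gamma(P,I_N)$ consists of complete, $T$-torsion-free $\cO^+_P$-modules, and $Z/T^N=\Gamma(P,I_N)$. Denote its differential by $\partial$.

Let $\fg$ be the graded algebra of $\cO_P^+$-linear endomorphisms of $\cP_P[1]\oplus Z$ which vanish on $Z$, where $\cP_P$ is the free $\cO^+_P$-module on our basis. An element $x\in\fg$ of degree $1$ consists of a matrix $\mathsf d$ and a map $i\colon\cP_P\to Z$. Put $R(x)=(\partial+x)^2$ and $D_x=[\partial+x,\cdot]$. Then $R(x)=0$ exactly when $\mathsf d$ is a differential and $i$ is a chain map, and
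\[
D_xR(x)=0,\qquad R(x+y)=R(x)+D_xy+y^2.
\]
Lifting the chain map $\cP/T\to\cB_1\to I_1$ gives $x_0=(\mathsf d_0,i_0)$ with $R(x_0)\in T\fg$.

\begin{lem}
The complex $(\fg/T^{1/2},D_{x_0})$ is $C\eps$-small.
\end{lem}
\begin{proof}
Up to a shift, it is the complex of sections over $P$ of the termwise tensor product
\[
\cP^\vee\otimes\Cone(\cP/T^{1/2}\to I_{1/2}).
\]
The terms have no higher cohomology on $P$, so it suffices to show that this complex of sheaves is $C\eps$-small. The maps $\cB_N\to I_N$ are quasi-isomorphisms for all $N\leq1$. Filter $\cB_{1/2}$ and $I_{1/2}$ by these subcomplexes, with $N$ increasing in steps of at most $\eta$. Since $\mathsf d_0$ acts trivially on the quotients, we may replace $I_{1/2}$ by $\cB_{1/2}$. Lemma \ref{lem:approx} lets us replace $\cB_{1/2}$ by $\cC_a/T^{1/2}$, with an error of $2\eps$. Finally, the termwise kernel and cokernel of $\cP/T^{1/2}\to\cC_a/T^{1/2}$ are annihilated by $T^{2\eps}$.
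\end{proof}

Assume that $c=C\eps\leq1/4$. Suppose that $x\equiv x_0$ modulo $T^{1/2}$, and that $R(x)=T^\nu\rho$ with $\nu\geq1$. Then $D_x\rho=0$, so the lemma gives $y$ with $T^c\rho\equiv D_xy$ modulo $T^{1/2}$. It follows that
\[
R(x-T^{\nu-c}y)=T^{\nu-c}(T^c\rho-D_xy)+T^{2\nu-2c}y^2\in T^{\nu+1/4}\fg.
\]
The iteration converges to a solution of $R(x)=0$ with $x\equiv x_0$ modulo $T^{1/2}$. On the interior of $P$, this is a differential on $\cP$, divisible by a positive power of $T$, together with a chain map $\cP\to\cL^+$. Its cone is complete, and is $C\eps$-small modulo $T^{1/2}$. Lemma \ref{lem:small}(2) completes the proof of Theorem \ref{thm:sheaf}(1). \qed

\subsection{The fibres}
In coordinates centred at $q$, the derived fibre $M_{(q,b)}$ is the Koszul complex of the operators $z_i-b_i$ on the stalk $M_q$. The fibre of $\cO^+$ is $\Lambda_0$, because division by $z_i-b_i$ preserves both the valuation at $q$ and convergence near $q$. The fibre of $\cC_H/T^N$ is therefore the Floer complex of $\phi_H(F_q,b)$ and $L$ modulo $T^N$. It is defined for every $N$ thanks to Lemma \ref{lem:adiabatic}. Equation \eqref{eq:chain} with $H=0$ gives the first assertion of Theorem \ref{thm:sheaf}(2).

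If $\pi_2(Q)=0$, we can choose $J$ regular at $q$ for all energies. Modify the constant chain by taking $N_{a_j}=j$ and letting $U_{a_j}$ shrink. On fibres it gives a map
\[
CF^*(\phi_H(F_q,b),L;\Lambda_0)\otimes\Lambda/\Lambda_0\to\cT(L)_{(q,b)}.
\]
By part (1) of the theorem, $\cL^+_{(q,b)}$ is complete. So this map comes from a map of the Floer complex to $\cL^+_{(q,b)}$, which is a $C\|H\|$-isomorphism modulo $T$. If $H$ is small, Lemma \ref{lem:small}(2) shows that it is a $C\|H\|$-isomorphism. Take $H=0$ in the transverse case, and invert $T$ in general. This proves Theorem \ref{thm:sheaf}. \qed

\section{The mirror equivalence}

\subsection{Special pairs}
Let $\Sigma\subset Q$ be the set of critical values of $\pi|_L$ and $\pi|_{L'}$. Call a transverse pair $(L,L')$ \emph{special} if:
\begin{enumerate}
\item $\Sigma$ is thin, and every fibre meets $L$ and $L'$ in totally disconnected sets;
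\item the points $q_x=\pi(x)$, for $x\in L\cap L'$, are distinct and lie outside $\Sigma$;
\item the constant triangle at each $x$, with sides on $(F_{q_x},L,L')$, has index $0$.
\end{enumerate}

\begin{lem}\label{lem:special}
Any transverse pair can be made special by applying Hamiltonian isotopies with arbitrarily $C^0$-small Hamiltonians to its two members.
\end{lem}
\begin{proof}
The index in (3) depends only on the three tangent planes. Shrinking a holomorphic triangle in $\mathbb C$ to a point, and taking the product of $n$ copies, gives a triple of index $0$. The symplectic group is connected and acts transitively on pairs of transverse Lagrangian planes. We can thus achieve (3) by applying to both branes a diffeomorphism which fixes $x$ and has a prescribed derivative there. It can be generated by a Hamiltonian of size $O(\rho^2)$ supported in a ball of radius $\rho$.

Condition (3) is open and (2) is generic. By jet transversality, the lines in $TL\cap\ker d\pi$ generically form a compact submanifold of dimension $n-1$ in the projectivisation of $TL$, and likewise for $L'$. So $\Sigma$ is thin. Distinct points can be moved independently, and $(n+1)(n-1)<n^2$. Hence generically no fibre contains $n+1$ critical points of $\pi|_L$. The other points of $L\cap F_q$ are isolated, so this set is countable.
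\end{proof}

Fix a special pair until the end of Section \ref{sec:points}. For small $\delta>0$ consider the untwisted complex
\[
\cH=\sHom_{\cO^+}(\cL^+,\cL'^+)/T^\delta\simeq\sHom_{\cO^+/T^\delta}(\cB_\delta(L),\cB_\delta(L')).
\]

\subsection{Away from the intersection points}

\begin{prop}\label{prop:away}
If $q_0\notin\pi(L\cap L')$, there is a neighbourhood $V$ of $q_0$ such that $\ms(\cH)$ misses the zero section over $V$ for all sufficiently small $\delta$.
\end{prop}
\begin{proof}
\emph{Step 1: choice of a system.} Choose a Lagrangian section near $q_0$. The sets $L\cap F_{q_0}$ and $L'\cap F_{q_0}$ are disjoint, compact and totally disconnected. Over a small closed ball $V'$ around $q_0$, therefore, $L$ is a finite disjoint union of compact sets $Z_i\subset V'\times\operatorname{int}D_i$, where the $D_i\subset\bR^n$ are closed balls which embed in $\bR^n/\bZ^n$. The same holds for $L'$ with balls $D'_j$, and we may arrange that
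\begin{equation}\label{eq:apart}
(D'_j-D_i)\cap\bZ^n=\emptyset.
\end{equation}
Let $V$ be the concentric open ball of one third the radius.

Fix a compatible structure $J_0$ and some $\theta\in\Theta_1$. For $\kappa<1$ the set
\[
\cJ=\{J\mid\|(J+J_0)^{-1}(J-J_0)\|_{C^0}<\kappa\}
\]
is open and contractible, and consists of uniformly bounded and uniformly tame structures. Take $\kappa$ so that $\cJ$ contains $J_\theta$, $J_L$, $J_{L'}$ and the structures defining $CF^*(L,L')$.

Apply the construction of Lemma \ref{lem:extend} separately to $L$ and to $L'$, starting from constant chains with $H=0$ at all points outside $\Sigma$. We keep $N_a=1$, keep $\theta$ fixed, and choose $dH_a$ as $C^1$-small as we like. We can then keep $J$ in $\cJ$. By \eqref{eq:red}, the resulting systems compute $\cH$.

\emph{Step 2: splitting.} We use the monotonicity lemma \cite{Si} in the following form. Consider a connected curve which passes through the centre of a ball of fixed radius and leaves that ball, and whose boundary inside the ball lies on $L$. Its area is bounded below by a positive constant. The proof uses only the pointwise bounds on $J$, so it applies to domain-dependent structures in $\cJ$.

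For $q\in V$, the lower boundary of a solution stays a definite distance from $\pi^{-1}(\partial V')$. Hence, for $\delta$ small, every solution with $l=0$ and energy at most $\delta$ lies over $V'$. Its upper boundary then lies in a single $Z_i$. Every sheet over $V$ comes from some $Z_i$, and we write it as $dg$ with $dg\in D_i$. Lifting the solution to $V'\times\bR^n$ shows that \eqref{eq:flux} holds for these lifts:
\[
dE_u=dg_{\rm out}-dg_{\rm in}.
\]
So $T^{E_u}$ is induced by a map $e(g_{\rm in})\to e(g_{\rm out})$, and involves no monomial $z^\gamma$ with $\gamma\neq0$. We conclude that
\[
\cB_\delta(L)|_V=\bigoplus_i\cO^+\otimes_{\Lambda_0}M_i,
\]
where $M_i$ is the bar complex formed from the sheaves $e(g)/T^\delta$ of the sheets belonging to $Z_i$. Define $M'_j$ from $L'$ in the same way.

By \eqref{eq:sum}, $M_i$ is a direct summand of $\cB_\delta(L)$, so Lemma \ref{lem:approx} applies to it. The sections $T^{\eps-g(q)}$ of Section \ref{sec:conv} now span a \emph{constant} finite free complex over $\Lambda_0/T^\delta$. Filtering by powers of $T$ shows that this complex is perfect over $\Lambda_0$. Thus:
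\begin{itemize}
\item[(i)] for every $\eps$, there is locally on $V$ an $\eps$-isomorphism from a constant perfect complex to $M_i$.
\end{itemize}
Outside $\Sigma$ use the constant chains, and filter by powers of $T^\eta$, where $\eta$ is less than the energy of every strip. This gives:
\begin{itemize}
\item[(ii)] locally on $V\setminus\Sigma$, the complex $M_i$ is a finite iterated extension of shifts of sheaves $e(g)/T^\eta$ with $dg\in D_i$.
\end{itemize}

\emph{Step 3: the estimate.} Let $M_{ij}=\sHom_{\Lambda_0}(M_i,M'_j)$. It is continuous by (i) and Lemma \ref{lem:small}. By (ii) and Lemma \ref{lem:remove},
\[
\ms(M_{ij})\subset V\times(D'_j-D_i).
\]
Property (i) also shows that $\sHom_{\Lambda_0}(M_i,\cdot)$ commutes with direct sums. Using \eqref{eq:sum} we obtain
\[
\cH\oplus\cH[-1]\simeq\sHom_{\cO^+}(\cB_\delta(L),\cB_\delta(L'))\simeq\bigoplus_{i,j}\bigoplus_{\gamma\in\bZ^n}M_{ij}\otimes e(\gamma).
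\]
The first isomorphism holds because $T^\delta$ acts as zero on $\cB_\delta(L')$. Hence $\ms(\cH)$ lies in the closed set $V\times\bigcup(D'_j-D_i+\bZ^n)$, which misses the zero section by \eqref{eq:apart}.
\end{proof}

\subsection{At the intersection points}\label{sec:points}

\begin{prop}\label{prop:special}
Theorem \ref{thm:ff} holds for special pairs.
\end{prop}
\begin{proof}
The linearised operator of the constant triangle at $x$ is injective, since its kernel consists of maps of zero energy. By (3) it is surjective as well, for any $J$. So there is a constant chain with $H=0$ for the pair at $q_x$. The energy function $E_x$ of the constant triangle is non-negative and vanishes at $q_x$. By \eqref{eq:flux} and the transversality of $L$ and $L'$, this minimum is non-degenerate.

Take $\delta$ less than the energy of every strip defining $CF^*(L,L')$, and of every non-constant strip or triangle at the points $q_x$. Then $CF^*(L,L')/T^\delta$ has zero differential. On a neighbourhood $U_x$ of $q_x$, Equation \eqref{eq:chain} identifies $\cL^+/T^\delta$ with $\bigoplus\ell_\tau/T^\delta$, with zero differential, and similarly for $L'$. Omitting shifts, we find
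\[
\cH|_{U_x}\simeq\bigoplus_{\tau,\tau'}\bigoplus_E e(E)/T^\delta,
\]
where $E$ runs over the solutions of $\tau'=\tau+dE$ modulo constants. By (2), only $E_x$ has a critical point at $q_x$. Shrinking $U_x$, we may assume that the other differentials $dE$ are uniformly bounded away from zero, and that $E_x$ is strictly convex. Over $U_x$, the morphism $\Phi^1(x)$ is $\pm T^{E_x}$, and $\Phi^1(x')=0$ for $x'\neq x$.

These statements persist when $\delta$ decreases. Cover $Q\setminus\bigcup U_x$ by finitely many sets $V$ as in Proposition \ref{prop:away}, and choose $\delta$ small enough for all of them. Then $\ms(\cH)$ meets the zero section only at the points $q_x$.

Let $B_x\subset U_x$ be a closed ball centred at $q_x$, and let $S_x$ be the restriction of $e(E_x)/T^\delta$ to $B_x$, extended by zero. By (b) and (c), $\ms(S_x)$ consists of covectors $dE_x+p$, where $p$ is zero or an outward conormal of $\partial B_x$. Since $E_x$ increases outwards, $\ms(S_x)$ meets the zero section only at $q_x$. Restriction followed by projection defines a map
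\[
\cH\to\bigoplus_xS_x.
\]
Near $q_x$ its fibre is the sum of the terms with $E\neq E_x$. The microsupport of its cone therefore misses the zero section everywhere. Lemmas \ref{lem:vanish} and \ref{lem:convex} give
\[
R\Gamma(Q,\cH)\simeq\bigoplus_xR\Gamma(B_x,S_x)\simeq\bigoplus_x\Lambda_0/T^\delta.
\]
The composite with $\Phi^1$ is diagonal, with entries $\pm T^{E_x(q_x)}=\pm1$. So $\Cone(\Phi^1)/T^\delta=0$. The source and target of $\Phi^1$ are complete, and hence $\Cone(\Phi^1)=0$.
\end{proof}

\subsection{Arbitrary pairs}\label{sec:general}
We use the quantitative form of Hamiltonian invariance; see \cite{FOOO,BCS}. Suppose that $K$ is transverse to $L$, and is the image of the brane $L$ under the flow of a Hamiltonian bounded by $\eps$. Counting discs with moving boundary condition gives cocycles in $CF^*(K,L;\Lambda_0)$ and $CF^*(L,K;\Lambda_0)$. The product with either one is homotopic to $T^\eps$ times the continuation map, and so has a homotopy inverse up to the factor $T^{2\eps}$. The proof is by gluing and the energy estimate, as in Lemma \ref{lem:approx}. It applies equally to the Floer complexes with a fibre, modulo $T$ and with the weights $z^{[\partial u]}$.

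Let $c$ be such a cocycle. Passing to the direct limit over $A_q$, we see that $\Phi^1(c)$ is a $C\eps$-isomorphism on every stalk modulo $T$. For small $\eps$ it is a $C\eps$-isomorphism by Lemma \ref{lem:small}(2).

\begin{proof}[Proof of Theorem \ref{thm:ff}]
Let $(L,L')$ be a transverse pair, and let $\eps$ be small. Lemma \ref{lem:special} gives a special pair $(K,K')$, obtained from it by Hamiltonians bounded by $\eps$. We may assume that $(K,L,L',K')$ is in general position. Products with the continuation cocycles, and with their images under $\Phi^1$, give a square
\[
\begin{array}{ccc}
CF^*(L,L';\Lambda_0)&\longrightarrow&\RHom(\cL^+,\cL'^+)\\
\downarrow&&\downarrow\\
CF^*(K,K';\Lambda_0)&\longrightarrow&\RHom(\cK^+,\cK'^+).
\end{array}
\]
It commutes up to homotopy, since $\Phi$ is an $A_\infty$ functor. The vertical maps are $C\eps$-isomorphisms, and the bottom map is a quasi-isomorphism by Proposition \ref{prop:special}. The top map is thus a $C\eps$-isomorphism. Up to isomorphism it does not depend on $K$ and $K'$, so we may let $\eps\to0$.
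\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The differential of $CF^*(L,L';\Lambda_0)$ has positive valuation. So this complex is a sum of copies of $\Lambda_0$ and of complexes $\Lambda_0\xrightarrow{T^\lambda}\Lambda_0$ with $\lambda>0$. Hence $\#(L\cap L')$ is the rank of the cohomology plus twice the number of torsion exponents. This proves (1).

Suppose that $\cL^+\cong\cL'^+$ and that $x\in L\setminus L'$. By (1), $\#(K\cap L)=\#(K\cap L')$ for every brane $K$ transverse to both. Choose such a $K$ through $x$, among the Hamiltonian images of $L$. An isotopy supported near $x$ can increase the first number without changing the second. This contradiction proves (2).

For (3) we may assume transversality, since continuation cocycles become isomorphisms over $\Lambda$. We must show that $\sHom_{\cO^+}(\cL^+,\cL'^+)\otimes\Lambda\to\sHom_\cO(\cL,\cL')$ is a quasi-isomorphism. Locally we may replace the two sheaves by the finite free complexes $\cP,\cP'$ of Section \ref{sec:conv}. The termwise Hom complex computes $\sHom_{\cO^+}(\cP,\cP')$, because both are complete and they agree modulo a power of $T$ dividing the differential. After inverting $T$ it computes $\sHom_\cO$, because the affinoid rings are regular of finite dimension. Finally, Tate's acyclicity theorem identifies cohomology on $Q$ with cohomology on $Y$.
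\end{proof}

\subsection{Generation}

\begin{lem}\label{lem:detect}
Let $L$ be a non-empty brane and let $M\in\widehat D(\cO^+,\alpha_X)$. If $\RHom(\cK^+,M)=0$ for every Hamiltonian image $K$ of $L$, then $M=0$.
\end{lem}
\begin{proof}
Fix $q$, and choose $K$ meeting $F_q$ transversely in a non-empty set. By \eqref{eq:chain}, for small $\delta$ the complex $\cK^+/T^\delta$ is, near $q$, a non-empty sum of modules $\ell_\tau/T^\delta$ with zero differential. Let $\cH=\sHom(\cK^+,M/T^\delta)$. Then $\cH_q$ is a non-empty sum of shifts of $M_q/T^\delta$.

For a function $f$ on $Q$, translation by $df$ is a Hamiltonian diffeomorphism preserving every fibre. It takes systems to systems, preserves energies, and replaces $\ell_\tau$ by $\ell_\tau\otimes e(f)$. The sheaf of $K-df$ is therefore $\cK^+\otimes e(-f)$. The hypothesis gives
\[
R\Gamma(Q,\cH\otimes e(f))=0\qquad\text{for all }f\in C^\infty(Q).
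\]
Choose $f\geq0$ vanishing only at $q$. The union of the sheaves $e(jf)$, for $j\geq1$, has stalk $\Lambda$ away from $q$. Since $\cH$ is torsion, $\varinjlim\cH\otimes e(jf)$ is the skyscraper sheaf $\cH_q$. Cohomology on $Q$ commutes with direct limits, so $\cH_q=0$. Thus $T$ is invertible on every stalk of $M$, and $M=0$ by completeness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
By Section \ref{sec:conv}, for every $\eps$ the complex $\cL^+/T$ locally receives an $\eps$-isomorphism from a finite extension of shifts of modules $\cO^+/T^\eta$, which is perfect. Since $Q$ is compact, it follows that $\RHom(\cL^+/T,\cdot)$ commutes with direct sums. The Yoneda functor between the complete categories therefore preserves coproducts, as this can be checked modulo $T$.

Its left adjoint takes the representable modules to the sheaves $\cL^+$, so the unit of the adjunction is an isomorphism on them. They generate the complete modules under cones and coproducts, and both functors preserve these operations. Hence the unit is always an isomorphism. By Lemma \ref{lem:detect} the Yoneda functor detects isomorphisms, so the counit is an isomorphism too.
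\end{proof}

\begin{thebibliography}{99}
\bibitem{A1} M. Abouzaid, \emph{Family Floer cohomology and mirror symmetry}, Proc. ICM Seoul 2014; arXiv:1404.2659.
\bibitem{A2} M. Abouzaid, \emph{The family Floer functor is faithful}, J. Eur. Math. Soc. 19 (2017); arXiv:1408.6794.
\bibitem{A3} M. Abouzaid, \emph{Homological mirror symmetry without correction}, J. Amer. Math. Soc. 34 (2021); arXiv:1703.07898.
\bibitem{AGV} M. Abouzaid, Y. Groman and U. Varolgunes, \emph{Fukaya category with supports}, arXiv:2609.35565.
\bibitem{ABC} G. Ambrosioni, P. Biran and O. Cornea, \emph{Approximability for Lagrangian submanifolds}, arXiv:2601.12506.
\bibitem{BCS} P. Biran, O. Cornea and E. Shelukhin, \emph{Lagrangian shadows and triangulated categories}, Ast\'erisque 426 (2021).
\bibitem{DG} W. Dwyer and J. Greenlees, \emph{Complete modules and torsion modules}, Amer. J. Math. 124 (2002).
\bibitem{F} K. Fukaya, \emph{Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).
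\bibitem{FOOO} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Displacement of polydisks and Lagrangian Floer theory}, J. Symplectic Geom. 11 (2013).
\bibitem{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.
\bibitem{GPS} S. Ganatra, J. Pardon and V. Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).
\bibitem{GVZ} S. Guillermou, C. Viterbo and B. Zhang, \emph{Density of fibers for the filtered Fukaya category of $T^*N$}, arXiv:2602.21759.
\bibitem{HKKP} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, \emph{Towards categorical K\"ahler geometry}, arXiv:2609.00978.
\bibitem{HS} H. Hofer and D. Salamon, \emph{Floer homology and Novikov rings}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{IK} Y. Ike and T. Kuwagaki, \emph{Microlocal categories over Novikov rings}, arXiv:2307.01561.
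\bibitem{KaS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.
\bibitem{KoS} M. Kontsevich and Y. Soibelman, \emph{Homological mirror symmetry and torus fibrations}, arXiv:math/0011041.
\bibitem{Ku} T. Kuwagaki, \emph{Almost equivalences between Tamarkin category and Novikov sheaves}, arXiv:2406.08245.
\bibitem{KZ} T. Kuwagaki and B. Zhang, \emph{Almost mathematics, persistence module, and Tamarkin category}, arXiv:2503.15933.
\bibitem{RS} M. Robalo and P. Schapira, \emph{A lemma for microlocal sheaf theory in the $\infty$-categorical setting}, Publ. Res. Inst. Math. Sci. 54 (2018).
\bibitem{Sch} P. Scholze, \emph{Wild Betti sheaves}, preprint, 2025.
\bibitem{Se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.
\bibitem{Si} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.
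\bibitem{Ta} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
\bibitem{Tu} J. Tu, \emph{On the reconstruction problem in mirror symmetry}, arXiv:1208.5912.
\bibitem{V} C. Viterbo, \emph{Sheaf quantization of Lagrangians and Floer cohomology}, arXiv:1901.09440.
\bibitem{Yu} H. Yuan, \emph{Family Floer program and non-archimedean SYZ mirror construction}, arXiv:2003.06106.
\end{thebibliography}

\end{document}
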